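\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Main Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title{Sup-norm Approximation on Pseudoconvex Domains in $\mathbb{C}^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

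\begin{document}

\begin{abstract}
We prove that on every smoothly bounded pseudoconvex domain in $\C^2$, each holomorphic function that is continuous up to the boundary is a uniform limit of holomorphic functions that are smooth up to the boundary. The same holds in the $C^k$ and Hardy norms, which answers a question of Sibony in dimension two. We make no assumption on the type, so sup-norm estimates for $\db$ may fail. In their place we construct a family of fractional integration operators that preserve holomorphic functions.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}

Approximation of holomorphic functions up to the boundary is one of the main reasons for seeking sup-norm estimates for $\db$. In this paper we prove the approximation theorem for all smoothly bounded pseudoconvex domains in $\C^2$, including those on which the estimates are false. For $0\le k\le\infty$, let $A^k(\Omega)$ be the space of holomorphic functions in $C^k(\Ob)$, and put $A(\Omega)=A^0(\Omega)$. Let $\cO(\Ob)$ be the space of functions holomorphic near $\Ob$.

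Around 1970, Henkin \cite{He}, Lieb \cite{Li} and Kerzman \cite{Ke} proved that $\cO(\Ob)$ is dense in $A(\Omega)$ when $\Omega$ is strictly pseudoconvex. The standard proof approximates locally by translations and patches the pieces with a bounded solution of $\db$. Such solutions also exist on domains of finite type in $\C^2$, by Fefferman and Kohn \cite{FK} and Range \cite{Ra}. In general they do not, as Sibony \cite{Si} showed in $\C^3$ and Berndtsson \cite{Be} showed in $\C^2$. Grundmeier, Simon and Stens{\o}nes \cite{GSS} asserted sup-norm estimates for all real-analytic pseudoconvex domains in $\C^3$, but Du \cite{Du} recently found a counterexample. In another direction, Forn{\ae}ss and Nagel \cite{FN} and Beatrous and Range \cite{BR} obtained uniform approximation from a holomorphic vector field pointing out of the domain near the weakly pseudoconvex points. The worm domain of Diederich and Forn{\ae}ss \cite{DF} has no such field, and there $\cO(\Ob)$ is not dense in $A(\Omega)$. See \cite{FFW} for a survey.

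For a general smooth pseudoconvex domain, the natural approximating class is therefore $A^\infty(\Omega)$. By work of Kohn \cite{Ko} and Catlin \cite{Ca}, this class is dense in every holomorphic $L^2$-Sobolev space. Sibony asked whether it is dense in $A^k(\Omega)$ \cite[Problem 5.1.1]{List}. The Sobolev result does not answer this, because passing to $C^k$ norms loses derivatives. We answer the question in $\C^2$, and we include the case $k=0$.

\begin{mainthm}\label{thm:density}
Suppose $\Omega$ is a bounded pseudoconvex domain in $\C^2$ with $C^\infty$ boundary.
\begin{enumerate}
\item $A^\infty(\Omega)$ is dense in $A^k(\Omega)$ for every integer $k\ge0$, and in the Hardy space $H^p(\Omega)$ for $1\le p<\infty$.
\item If $h\in H^\infty(\Omega)$ and $g\in C(\Ob)$, then there are $h_j\in A^\infty(\Omega)$ converging to $h$ locally uniformly such that
\[
\limsup_{j\to\infty}\norm{g+h_j}_\infty\le\norm{g+h}_\infty .
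\]
\end{enumerate}
\end{mainthm}

For $g=0$, part (2) is the bounded pointwise approximation theorem, which Cole and Range \cite{CR} proved for strictly pseudoconvex domains. Part (2) also shows that the optimal sup-norm bound for a solution of $\db$ can be approached by smooth solutions.

\begin{cor}\label{cor:dbar}
Let $\Omega$ be as above, and let $f$ be a $\db$-closed $(0,1)$-form that is smooth on $\Ob$. If $\db u=f$ has a solution with $\norm{u}_\infty<C$, then it has a solution in $C^\infty(\Ob)$ with $\norm{u}_\infty<C$.
\end{cor}

Main Theorem \ref{thm:density} reduces Mergelyan's theorem in $\C^2$ to the approximation of functions in $A^\infty(\Omega)$. This gives the following result, again with no condition on the type.

\begin{mainthm}\label{thm:mergelyan}
Suppose $\Omega$ is a bounded pseudoconvex domain in $\C^2$ with $C^\infty$ boundary. Assume there are $\lambda\ge1$, positive numbers $\epsilon_j\to0$ and pseudoconvex open sets $D_j$ such that
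\[
\{\dist(\cdot,\Ob)<\epsilon_j^\lambda\}\subset D_j\subset\{\dist(\cdot,\Ob)<\epsilon_j\}.
\]
Then Main Theorem \ref{thm:density} holds with $\cO(\Ob)$ in place of $A^\infty(\Omega)$. In particular, this is so if $\Omega$ has a defining function that is plurisubharmonic near $\partial\Omega$.
\end{mainthm}

The paper is organized as follows. Section \ref{section:examples} gives examples, and section \ref{section:ingredients} explains the method and fixes notation. In section \ref{section:L2}, we solve the tangential Cauchy-Riemann equation modulo a high power of the Levi form. In section \ref{section:symbol}, we use this to correct the symbol of the normal derivative. In section \ref{section:operators}, we turn powers of the corrected symbol into operators on holomorphic functions. The main theorems are proved in section \ref{section:proof}. In section \ref{section:higher}, we comment on higher dimensions, where we do not settle Sibony's question.

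\section{Examples}\label{section:examples}

The following domains illustrate the two theorems.

\begin{example}
Let $\Omega$ be a worm domain \cite{DF} with large winding. Main Theorem \ref{thm:density} applies to it, although the conclusion of Main Theorem \ref{thm:mergelyan} is false. The boundary contains an annulus in $\{z_1=0\}$. The complex line spanned by $\partial/\partial z_1$ is transversal to the boundary there, but the real normal turns inside this line as one moves across the annulus. Thus no translation pushes the whole annulus inward. Fractional powers of $\partial/\partial z_1$ still make sense, and they are the model for our construction.
\end{example}

\begin{example}
Let $f_1,\dots,f_r$ be entire functions on $\C^2$. Let $\phi\ge0$ be a smooth, convex, nondecreasing function that vanishes on an interval $[0,t_1]$. Let $\Omega$ be a bounded component of
\[
\Big\{\sum_{j=1}^r\phi(|f_j|^2)<1\Big\},
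\]
where $1$ is a regular value of the sum. The boundary is Levi flat on any open piece where only one summand is nonzero. Both main theorems apply.
\end{example}

\section{Key Ingredients in the Proof}\label{section:ingredients}

We construct linear operators $T_s$ that depend holomorphically on $s$ for $\Re s>0$. They tend to the identity as $s\to0$, and they are smoothing when $\Re s$ is large. Approximation then follows by analytic continuation in $s$.

The first candidate for $T_s$ is integration of order $s$ along the normal, which does not preserve holomorphic functions. As in the method of \cite{GSS}, we begin with such a non-holomorphic object and correct it by solving $\db$-problems; we use no result of that paper. We correct the symbol until the remaining error is so smooth that $L^2$ theory can remove it.

Two earlier ideas are related to this. Our operators are finite-order versions of microdifferential operators acting on holomorphic functions, as in Bony and Schapira \cite{BSc}. Correcting a transversal field so that it nearly commutes with $\db$ is the idea of the vector field method of Boas and Straube \cite{BSt}. That method needs an almost real field and is obstructed on the worm domain. Our correction may have any phase.

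\subsection{A Frame Near the Boundary}

Let $M=\partial\Omega$. Choose a defining function $\rho\in C^\infty(\C^2)$ that equals twice the signed distance to $M$ near $M$. Put $\delta=-\rho$ and $\rho_j=\partial\rho/\partial z_j$. Near $M$, the vectors
\[
N=(\overline{\rho_1},\overline{\rho_2}),\qquad L=(-\rho_2,\rho_1)
\]
form a unitary frame that is constant along normal lines, and $N$ is the outer unit normal. We use the same letters for the fields $\sum N_j\partial/\partial z_j$ and $\sum L_j\partial/\partial z_j$. Then $N\rho=1$ and $L\rho=0$. Fix a small $\epsilon_0>0$ and put
\[
V=\{0\le\delta\le2\epsilon_0\},\qquad V'=\{0\le\delta\le\epsilon_0\}.
\]

With $N$ and $L$ evaluated at $z$, Taylor's formula gives
\[
\delta(z-tN+wL)=\delta(z)+2t+O(t^2+|w|^2).
\]
Hence there are $t_0,c_0>0$ such that, for $z\in V$ and $0\le t\le t_0$,
\begin{equation}\label{eq:disc}
\delta\ge\tfrac12(\delta(z)+t)\quad\text{on}\quad
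\Delta(z,t)=\{z-tN+wL:\ |w|^2\le c_0(\delta(z)+t)\}.
\end{equation}

Define smooth $(0,1)$-forms $\alpha,\beta,\gamma,\theta$ near $M$ by
\begin{equation}\label{eq:structure}
\db L_j=\alpha L_j+\beta N_j,\qquad \db N_j=\gamma L_j+\theta N_j\qquad(j=1,2).
\end{equation}
Let $a,b,c,d$ be their respective values on $\Lb$. Applying $\Lb$ to $\sum\rho_jL_j=0$ gives
\[
b=-\sum_{j,k}\rho_{j\bar k}L_j\overline{L_k}.
\]
So $b$ is real, and it is the Levi form up to sign. Write $N-\Nb=iY$, where $Y$ is a real field tangent to $M$, and put $\varphi=|z|^2$. By \eqref{eq:structure},
\begin{equation}\label{eq:bracket}
[\Lb,L]=aL-\bar a\Lb+ibY,\qquad \Lb L\varphi=1+aL\varphi+bN\varphi .
\end{equation}

\subsection{Symbols}

For $\xi\in\C^2$, put
\[
\tau=N_1\xi_1+N_2\xi_2,\qquad \eta=(L_1\xi_1+L_2\xi_2)/\tau\quad(\tau\ne0).
\]
One should think of $\tau$ as the normal derivative and of $\eta$ as the ratio of the tangential derivative to the normal one. Let $\db$ act in $z$ with $\xi$ fixed. By \eqref{eq:structure},
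\[
\db\tau/\tau=\theta+\gamma\eta,\qquad \db\eta=\beta+(\alpha-\theta)\eta-\gamma\eta^2 .
\]

A \emph{symbol} is a polynomial $\omega=\sum_j\omega_j\eta^j$ whose coefficients are functions or $(0,q)$-forms in $z$. Then $\db\omega$ is again a symbol, with coefficients
\begin{equation}\label{eq:dbsymbol}
(\db\omega)_j=\db\omega_j+(j+1)\beta\wedge\omega_{j+1}+j(\alpha-\theta)\wedge\omega_j-(j-1)\gamma\wedge\omega_{j-1},
\end{equation}
where $\omega_{-1}=0$. Since $\eta$ takes every complex value as $\xi$ varies, the identities $\db^2=0$ and $\db(\theta+\gamma\eta)=0$ hold coefficient by coefficient. Our goal is a symbol $u$ for which $\tau e^u$ is holomorphic to high order along $\{\rho=\eta=0\}$.

\subsection{Kohn's Theorem}

Let $W^m$ denote the $L^2$-Sobolev space of order $m$. In the proof of Main Theorem \ref{thm:density}, pseudoconvexity enters only through the following result; see \cite{Ko} and \cite[Chapter 5]{Str}.

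\begin{thm}[Kohn]\label{thm:kohn}
Let $\Omega\subset\C^n$ be a smoothly bounded pseudoconvex domain, and let $m\ge0$ be an integer.
\begin{enumerate}
\item There is a bounded linear operator $S$ from the $\db$-closed $(0,1)$-forms in $W^m(\Omega)$ to $W^m(\Omega)$ with $\db Sf=f$.
\item There is a projection onto the holomorphic functions that is bounded on each of $W^0(\Omega),\dots,W^m(\Omega)$.
\item If $f$ is a $\db$-closed $(0,1)$-form smooth on $\Ob$, then $\db u=f$ has a solution in $C^\infty(\Ob)$.
\end{enumerate}
\end{thm}

We recall a known consequence \cite{Ca}.

\begin{lemma}\label{lem:sobolev}
$A^\infty(\Omega)$ is dense in the space of holomorphic functions in $W^m(\Omega)$.
\end{lemma}

\begin{proof}
Let $h_m\in W^m$ be holomorphic, and let $\epsilon>0$. Given a holomorphic $h_j\in W^j$, approximate it in $W^j$ by a function in $C^\infty(\Ob)$ and apply a projection that is bounded on $W^j$ and $W^{j+1}$. This gives a holomorphic $h_{j+1}\in W^{j+1}$ with $\norm{h_{j+1}-h_j}_{W^j}<2^{-j-1}\epsilon$. The sequence converges in every Sobolev norm, and its limit is within $\epsilon$ of $h_m$ in $W^m$.
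\end{proof}

\section{$L^2$ Estimates Modulo the Levi Form}\label{section:L2}

The operator $\Lb$ is not surjective on $M$. We show that it becomes surjective if we allow an error divisible by an arbitrarily high power of $b$.

\begin{prop}\label{prop:solve}
Let $K,m,\nu$ be positive integers. Let $B$ be a smooth $K\times K$ matrix function on $M$, and let $f\in C^\infty(M,\C^K)$. Then there are $u,v\in C^m(M,\C^K)$ such that
\[
\Lb u+Bu=f+b^\nu v .
\]
\end{prop}

\subsection{Norms with a parameter}

Let $R$ be a positive integer, let $\Delta_M\ge0$ be the Laplacian of $M$, and put
\[
\Lambda=(1+R^2+\Delta_M)^{1/2},\qquad \norm{\phi}_\ell=\norm{\Lambda^\ell\phi}_{L^2(M)},\qquad \norm{\phi}=\norm{\phi}_0 .
\]
Then $R\norm{\phi}_{\ell-1}\le\norm{\phi}_\ell$. Throughout this section, constants are independent of $R$. If $g$ is a smooth function and $X$ is a smooth vector field on $M$, then
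\begin{equation}\label{eq:comm}
\begin{aligned}
\norm{g\phi}_\ell&\le C\norm{\phi}_\ell,&
\norm{[\Lambda^\ell,g]\phi}_{\ell'}&\le C\norm{\phi}_{\ell+\ell'-1},\\
\norm{X\phi}_\ell&\le C\norm{\phi}_{\ell+1},&
\norm{[\Lambda^\ell,X]\phi}_{\ell'}&\le C\norm{\phi}_{\ell+\ell'} .
\end{aligned}
\end{equation}
To see that the constants are uniform, note that $\Lambda$ is the action of $(1+\Delta_{M\times S^1})^{1/2}$ on functions of the form $\phi(z)e^{iRx}$. The powers of this fixed operator are pseudodifferential operators on $M\times S^1$ \cite{Se}, and \eqref{eq:comm} is a case of the usual estimates there.

\begin{lemma}\label{lem:interp}
For every real $r$, every $\nu\ge1$ and every smooth $\phi$,
\[
\norm{b\phi}_{1-r}\le\norm{b^\nu\phi}_{\nu-r}+C\norm{\phi}_{-r}.
\]
\end{lemma}

\begin{proof}
Put $x_j=\norm{b^j\phi}_{j-r}$. For $j\ge1$ and $\ell=j-r$, since $b$ is real,
\[
x_j^2=\langle\Lambda^{2\ell}b^{j-1}\phi,b^{j+1}\phi\rangle+\langle[\Lambda^{2\ell},b]b^{j-1}\phi,b^j\phi\rangle
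\le x_{j-1}x_{j+1}+Cx_{j-1}x_j .
\]
Hence $x_j\le\epsilon x_{j+1}+C_\epsilon x_{j-1}$ for every $\epsilon>0$. It follows by induction on $j$ that $x_j\le\epsilon x_{j+1}+C'_\epsilon x_0$ for every $\epsilon>0$. Indeed, insert the inequality for $x_{j-1}$ with a much smaller $\epsilon$, and absorb the resulting multiple of $x_j$. Taking $\epsilon=1$ for $j=1,\dots,\nu-1$ gives $x_1\le x_\nu+Cx_0$.
\end{proof}

\subsection{The basic estimate}

We use Kohn's weight $R|z|^2$, with the same $R$ as above. Put
\[
P=\Lb+R(\Lb\varphi),\qquad Q=L-R(L\varphi).
\]

\begin{lemma}\label{lem:basic}
For every smooth $\psi$,
\[
R\norm{\psi}^2\le C\big(\norm{Q\psi}^2+\norm{\psi}^2+\norm{b\psi}_1^2\big).
\]
\end{lemma}

\begin{proof}
The adjoints in $L^2(M)$ are $Q^*=-P+e$ and $P^*=-Q+\bar e$, where $e$ is a smooth function independent of $R$. By \eqref{eq:bracket},
\begin{align*}
[P,Q]&=[\Lb,L]-R\Lb L\varphi-RL\Lb\varphi\\
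&=aQ-\bar aP+ibY-2R-2Rb\Re(N\varphi).
\end{align*}
Since $Q^*Q-P^*P=-[P,Q]+eQ-\bar eP$, we obtain
\[
\norm{P\psi}^2+2R\norm{\psi}^2\le\norm{Q\psi}^2+C\big(\norm{Q\psi}+\norm{P\psi}+\norm{bY\psi}+R\norm{b\psi}\big)\norm{\psi}.
\]
Now $\norm{bY\psi}\le C\norm{b\psi}_1+C\norm{\psi}$ and $R\norm{b\psi}\le\norm{b\psi}_1$. Absorbing the term with $\norm{P\psi}$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:solve}}

Let $r=m+\nu+2$ and $\phi\in C^\infty(M,\C^K)$. We apply Lemma \ref{lem:basic} to the components of $\psi=\Lambda^{-r}\phi$. By \eqref{eq:comm},
\begin{align*}
\norm{Q\psi}&\le\norm{Q\phi}_{-r}+C\norm{\phi}_{-r}+CR\norm{\phi}_{-r-1}\le\norm{Q\phi}_{-r}+C\norm{\phi}_{-r},\\
\norm{b\psi}_1&\le\norm{b\phi}_{1-r}+C\norm{\phi}_{-r}.
\end{align*}
Also $(P+B)^*=-Q+\bar e+B^*$. Using Lemma \ref{lem:interp}, we get
\[
R\norm{\phi}_{-r}^2\le C\big(\norm{(P+B)^*\phi}_{-r}^2+\norm{b^\nu\phi}_{\nu-r}^2+\norm{\phi}_{-r}^2\big).
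\]
Fix $R$ so large that the last term can be absorbed. Then
\[
\big((P+B)^*\phi,\ b^\nu\phi\big)\longmapsto\langle\phi,e^{-R\varphi}f\rangle
\]
is a well-defined bounded functional on a subspace of $W^{-r}(M)\times W^{\nu-r}(M)$. By the Hahn-Banach theorem, there are $\tilde u\in W^r(M)$ and $\tilde v\in W^{r-\nu}(M)$ with
\[
(P+B)\tilde u+b^\nu\tilde v=e^{-R\varphi}f .
\]
Take $u=e^{R\varphi}\tilde u$ and $v=-e^{R\varphi}\tilde v$. Since $M$ has real dimension three, both are of class $C^m$. \qed

\section{Setting up the Symbol}\label{section:symbol}

We write $x^+=\max(x,0)$.

\begin{prop}\label{prop:symbol}
Let $K\ge2$ and $m\ge1$. There is a symbol $u$ with coefficients in $C^{m+1}(V)$ such that $\omega=\theta+\gamma\eta+\db u$ has the form
\[
\omega=\sum_j\rho^{(K-j)^+}\sigma_j\,\eta^j ,
\]
where the $\sigma_j$ are $(0,1)$-forms of class $C^m(V)$.
\end{prop}

The proof takes the next two subsections. Put $m'=m+2K+2$.

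\subsection{The tangential equation}

We first arrange that $\omega_j(\Lb)=0$ on $M$ for $0\le j<K$. By \eqref{eq:dbsymbol}, this is the system
\begin{equation}\label{eq:system}
(\mathcal Du)_j:=\Lb u_j+(j+1)bu_{j+1}+j(a-d)u_j-(j-1)cu_{j-1}=f_j,\qquad 0\le j<K,
\end{equation}
for $u_0,\dots,u_K$. Here $f_0=-d$, $f_1=-c$, and $f_j=0$ otherwise.

If the last unknown is set equal to zero, the left side has the form in Proposition \ref{prop:solve}. Hence there are $u'_j,v_j\in C^{m'}(M)$, with $u'_K=0$, such that
\[
(\mathcal Du')_j=f_j+b^{2K}v_j,\qquad 0\le j<K .
\]

We remove the error by division. Put $u''_{-1}=u''_0=0$, and for $0\le j<K$ require
\begin{equation}\label{eq:recursion}
(j+1)b\,u''_{j+1}=b^{2K}v_j-\Lb u''_j-j(a-d)u''_j+(j-1)cu''_{j-1}.
\end{equation}
Suppose $u''_i\in b^{2K-2i+1}C^{m'-i+1}(M)$ for all $i\le j$. Then the right side of \eqref{eq:recursion} lies in $b^{2K-2j}C^{m'-j}(M)$. So \eqref{eq:recursion} has a solution $u''_{j+1}\in b^{2K-2j-1}C^{m'-j}(M)$, and the induction continues.

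Now $u=u'-u''$ solves \eqref{eq:system}, and its coefficients lie in $C^{m'-K+1}(M)$. Extend them to $V$ so that they are constant along normal lines.

\subsection{The normal equation}

For $i=0,\dots,K$, we modify $u$ in turn so that
\begin{equation}\label{eq:stage}
\omega_j=\rho^{\min(i,(K-j)^+)}\sigma_j,\qquad\sigma_j\in C^{m'-K-i}(V),\qquad\text{for all }j .
\end{equation}
This holds for $i=0$. Assume it holds for some $i<K$. We claim that
\begin{equation}\label{eq:tangential}
\sigma_j(\Lb)=0\ \text{ on }M\qquad\text{for }j<K-i .
\end{equation}
For $i=0$, this is \eqref{eq:system}. For $i\ge1$ and $j<K-i$, the forms $\omega_{j-1},\omega_j,\omega_{j+1}$ are all divisible by $\rho^i$. Since $\db\omega=0$, formula \eqref{eq:dbsymbol} gives
\[
i\rho^{i-1}\db\rho\wedge\sigma_j=O(|\rho|^i).
\]
Thus $\db\rho\wedge\sigma_j=0$ on $M$, which is \eqref{eq:tangential}.

Put $w=\sum_{j<K-i}\sigma_j(\Nb)\eta^j$, and replace $u$ by $u-\rho^{i+1}w/(i+1)$. This replaces $\omega$ by
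\[
\omega-\rho^iw\,\db\rho-\frac{\rho^{i+1}}{i+1}\,\db w .
\]
For $j<K-i$, the form $\sigma_j-\sigma_j(\Nb)\db\rho$ vanishes on $M$ by \eqref{eq:tangential}. It is therefore $\rho$ times a form of class $C^{m'-K-i-1}$, so the new $\omega_j$ is divisible by $\rho^{i+1}$. The other coefficients change only by multiples of $\rho^{i+1}$. This gives \eqref{eq:stage} for $i+1$. The case $i=K$ is Proposition \ref{prop:symbol}. \qed

\subsection{Complex powers}

For $s\in\C$, define $\db_s=\db-s(\theta+\gamma\eta)$, so that locally $\db(\tau^{-s}q)=\tau^{-s}\db_sq$. Expand and truncate:
\[
e^{-su}=\sum_{j\ge0}q_j(z,s)\eta^j,\qquad q=\sum_{j=0}^Kq_j\eta^j .
\]
The $q_j$ are entire functions of $s$ with values in $C^{m+1}(V)$. At $s=0$, we have $q_0=1$ and $q_j=0$ for $j\ge1$. We claim that
\begin{equation}\label{eq:error}
\db_sq=s\sum_{j=0}^{K+1}\rho^{(K-j)^+}e_j(z,s)\,\eta^j ,
\end{equation}
where the $e_j$ are entire in $s$ with values in the $(0,1)$-forms of class $C^m(V)$.

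For $j<K$, the $j$th coefficient of $\db_sq$ equals that of $\db_se^{-su}=-s\omega e^{-su}$. It is therefore $-s\sum_{i\le j}\omega_iq_{j-i}$, and each $\omega_i$ here is divisible by $\rho^{K-j}$. The coefficients with $j=K$ and $j=K+1$ involve only $q_{K-1}$, $q_K$ and $\db q_K$, which vanish at $s=0$. This proves \eqref{eq:error}.

\section{Passing from Symbols to Operators}\label{section:operators}

Fix $m\ge3$, put $K=2m+8$, and let $q$ be the symbol just constructed. In this section $h$ is a holomorphic function on $\Omega$ with $|h|\le C\delta^{-3}$, and constants may depend on $h$. By the mean value inequality, every function in $H^p(\Omega)$, $1\le p\le\infty$, satisfies such a bound.

\subsection{Fractional integrals}

For $z\in V$ and $0\le t\le t_0$ with $\delta(z)+t>0$, put
\[
U_j(z,t)=\frac{d^j}{dw^j}\Big|_{w=0}h(z-tN+wL),
\]
where $N$ and $L$ are evaluated at $z$.

Let $D^I$ be a real derivative in $z$. Each differentiation falls either on one of the $j$ factors $L$ or on the point $z-tN$. Hence $D^IU_j$ is a finite sum, with smooth coefficients, of functions $U_i$ formed from $\partial^Jh$ in place of $h$, where $i\le j$ and $|J|\le|I|$. Write $\delta=\delta(z)$. Cauchy's estimates and \eqref{eq:disc} give
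\begin{equation}\label{eq:cauchy}
|D^IU_j(z,t)|\le C(\delta+t)^{-j/2}\max_{|J|\le|I|}\ \sup_{\Delta(z,t)}|\partial^Jh|\le C(\delta+t)^{-j/2-|I|-3}.
\end{equation}

Choose a smooth $\chi:[0,t_0]\to[0,1]$ that equals $1$ near $0$ and vanishes near $t_0$. For $\Re s>0$ and $z\in V\setminus M$, define
\[
F_j(z,s)=\frac1{\Gamma(s+j)}\int_0^{t_0}\chi(t)\,t^{s+j-1}U_j(z,t)\,dt .
\]
For a symbol $\omega$, put $\Op_s(\omega)h=\sum_j\omega_jF_j$. As $s\to0$ through positive values, the positive measures
\[
d\mu_s=\chi(t)\,t^{s-1}dt/\Gamma(s)
\]
converge weakly on $[0,t_0]$ to the unit mass at $0$.

\begin{lemma}\label{lem:intertwine}
On $V\setminus M$,
\[
\db\Op_s(q)h=\Op_s(\db_sq)h+\sum_{j=0}^Kq_jE_j ,
\]
where, with $U_{-1}=0$,
\[
E_j=\frac1{\Gamma(s+j)}\int_0^{t_0}\chi'(t)\,t^{s+j-1}\big(j\beta U_{j-1}-t\theta U_j\big)\,dt .
\]
\end{lemma}

\begin{proof}
Since $h$ is holomorphic, $\db$ acts on $U_j$ only through $L$ and $N$. Moreover, an extra derivative of $h$ in the direction $N$ turns $U_j$ into $-\partial_tU_j$. Thus \eqref{eq:structure} gives
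\[
\db U_j=j\alpha U_j-j\beta\,\partial_tU_{j-1}-t\gamma U_{j+1}+t\theta\,\partial_tU_j .
\]
Multiply by $\chi t^{s+j-1}/\Gamma(s+j)$ and integrate by parts in $t$. There are no boundary terms, because $\Re s>0$ and the second term is absent when $j=0$. We obtain
\[
\db F_j=j\beta F_{j-1}+\big(j\alpha-(s+j)\theta\big)F_j-(s+j)\gamma F_{j+1}+E_j .
\]
On the other hand,
\[
\db_s\eta^j=j\beta\eta^{j-1}+\big(j\alpha-(s+j)\theta\big)\eta^j-(s+j)\gamma\eta^{j+1}.
\]
The lemma follows from the product rule.
\end{proof}

\subsection{Estimating the error}

Choose $\kappa\in C^\infty(\Ob)$ that equals $1$ on $V'$ and is supported in $\{\delta<2\epsilon_0\}$. On $\Omega$, put
\[
G_s=\kappa\Op_s(q)h+(1-\kappa)h,\qquad f_s=\db G_s .
\]

\begin{lemma}\label{lem:estimates}
The map $s\mapsto f_s$ is holomorphic on $\{\Re s>0\}$ with values in $W^m(\Omega)$. As $s\to0$ through positive values, $f_s\to0$ in $W^m(\Omega)$ and $G_s\to h$ locally uniformly. If $\Re s>m+3$, then $G_s\in W^m(\Omega)$.
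\end{lemma}

\begin{proof}
By Lemma \ref{lem:intertwine} and \eqref{eq:error},
\begin{equation}\label{eq:fs}
f_s=s\kappa\sum_{j=0}^{K+1}e_j\,\rho^{(K-j)^+}F_j+\kappa\sum_{j=0}^Kq_jE_j+\big(\Op_s(q)h-h\big)\db\kappa .
\end{equation}
We bound the derivatives of order at most $m$ of each of the three terms.

By \eqref{eq:cauchy}, these derivatives of $\rho^{(K-j)^+}F_j$ are at most
\[
\frac C{|\Gamma(s+j)|}\int_0^{t_0}t^{\Re s+j-1}(\delta+t)^{(K-j)^+-j/2-m-3}\,dt .
\]
For $j=0$, the integrand is at most $Ct^{\Re s-1}$. For $1\le j\le K+1$, use $t^{j-1}\le(\delta+t)^{j-1}$. The resulting exponent of $\delta+t$ is
\[
(K-j)^++j/2-m-4\ \ge\ K/2-m-4=0,
\]
so the integrand is at most $Ct^{\Re s}$. The bounds obtained are independent of $z$, locally uniform on $\{\Re s>0\}$, and uniform for $0<s\le1$. Because of the factor $s$, the first term of \eqref{eq:fs} tends to zero as $s\to0$.

The forms $E_j$ involve only values of $t$ bounded away from $0$. They are therefore entire in $s$ with values in $C^m(V)$. Each product $q_jE_j$ vanishes at $s=0$: for $j\ge1$ because $q_j$ does, and for $j=0$ because $1/\Gamma(s)$ does.

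The last term of \eqref{eq:fs} is supported in a fixed compact subset of $V\setminus M$. On such sets, $U_j$ is smooth up to $t=0$. Hence the $F_j$ are bounded in $C^m$, locally uniformly in $s$ and uniformly for $0<s\le1$, and $F_0\to h$ in $C^m$ as $s\to0$. Consequently $\Op_s(q)h\to h$ in $C^m$ on these sets.

This proves both convergence statements. It also shows that $f_s$ is locally bounded in $W^m(\Omega)$. Since $f_s$ is pointwise holomorphic in $s$, it is holomorphic with values in $W^m(\Omega)$.

Finally, let $\Re s>m+3$. By \eqref{eq:cauchy}, all derivatives of $F_j$ of order at most $m$ are bounded by $C\int_0^{t_0}t^{\Re s-m-4}dt<\infty$. Hence $G_s\in W^m(\Omega)$.
\end{proof}

With $S$ as in Theorem \ref{thm:kohn}, we now define
\[
T_sh=G_s-Sf_s .
\]
This function is holomorphic on $\Omega$. On $V'\setminus M$, it is given by
\begin{equation}\label{eq:Ts}
T_sh=\sum_{j=0}^Kq_jF_j-Sf_s .
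\end{equation}

\section{Proof of the Main Theorems}\label{section:proof}

\subsection{Main Theorem \ref{thm:density}, part (1)}

We treat the two cases together.
\begin{itemize}
\item If $\cX=A^k(\Omega)$, put $m=k+3$ and $\cY=C^k(V')$.
\item If $\cX=H^p(\Omega)$, put $m=3$ and $\cY=C([0,\epsilon_0/2],L^p(M))$. We identify a function $g$ on $V'$ with the family of functions $\zeta\mapsto g(\zeta-yN)$ on $M$, for $0\le y\le\epsilon_0/2$.
\end{itemize}
In the second case we use Stein's theorem \cite{St}: a function in $H^p(\Omega)$ has admissible limits almost everywhere, and its admissible maximal function lies in $L^p(M)$.

In both cases, $\cX$ consists of the holomorphic functions whose restrictions to $V'$ lie in $\cY$, and the two norms are equivalent on $\cX$. Functions in $C^m(V')$ act boundedly on $\cY$ by multiplication. By the Sobolev embedding theorem, $W^m(\Omega)$ maps continuously into $\cY$.

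Let $h\in\cX$. The maps $t\mapsto U_j(\cdot,t)$ are continuous from $(0,t_0]$ to $\cY$, and
\begin{equation}\label{eq:Y}
\norm{U_j(\cdot,t)}_{\cY}\le Ct^{-j/2},\qquad U_0(\cdot,t)\to h\ \text{ in }\cY\ \text{ as }t\to0 .
\end{equation}
For $A^k(\Omega)$, this follows from the first inequality in \eqref{eq:cauchy} and the uniform continuity of $\partial^Jh$ for $|J|\le k$. For $H^p(\Omega)$, the discs $\Delta(\zeta-yN,t)$ lie in an admissible region at $\zeta$ of fixed aperture, by \eqref{eq:disc}. So \eqref{eq:Y} follows from \eqref{eq:cauchy}, Stein's theorem and dominated convergence.

By \eqref{eq:Y}, each $F_j(\cdot,s)$ is a holomorphic function of $s$ on $\{\Re s>0\}$ with values in $\cY$. Each remains bounded as $s\to0$ through positive values, and
\[
F_0(\cdot,s)=\int U_0(\cdot,t)\,d\mu_s(t)\longrightarrow h\quad\text{in }\cY .
\]
Recall that $q_0\to1$ and $q_j\to0$ for $j\ge1$. By \eqref{eq:Ts} and Lemma \ref{lem:estimates}, the map $s\mapsto T_sh$ is holomorphic with values in $\cX$, and $T_sh\to h$ in $\cX$ as $s\to0$.

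Let $\cX_0$ be the closure of $A^\infty(\Omega)$ in $\cX$. If $\Re s>m+3$, then $T_sh\in W^m(\Omega)$ by Lemma \ref{lem:estimates}, and hence $T_sh\in\cX_0$ by Lemma \ref{lem:sobolev}. So the class of $T_sh$ in the Banach space $\cX/\cX_0$ is a holomorphic function of $s$ that vanishes on an open set. By the identity theorem, $T_sh\in\cX_0$ whenever $\Re s>0$. Letting $s\to0$ gives $h\in\cX_0$. \qed

\subsection{Main Theorem \ref{thm:density}, part (2)}

Let $h\in H^\infty(\Omega)$, and take $m=3$ and $\cY=C(V')$. The maps $t\mapsto U_j(\cdot,t)$ are still continuous for $t>0$, and the first estimate in \eqref{eq:Y} still holds. Hence $T_sh\in A(\Omega)$ for $s>0$, and $T_sh-F_0\to0$ uniformly on $V'$ as $s\to0$. Since $g$ is uniformly continuous,
\[
g(z)+T_sh(z)=\int(g+h)(z-tN)\,d\mu_s(t)+o(1)
\]
uniformly on $V'$. By Lemma \ref{lem:estimates}, $T_sh\to h$ uniformly on compact subsets of $\Omega$, and in particular on $\Omega\setminus V'$. Therefore
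\[
\limsup_{s\to0}\norm{g+T_sh}_\infty\le\norm{g+h}_\infty .
\]
By part (1), we can choose $h_j\in A^\infty(\Omega)$ with $\norm{h_j-T_{1/j}h}_\infty<1/j$. \qed

\subsection{Corollary \ref{cor:dbar}}

By Theorem \ref{thm:kohn}, there is a solution $g\in C^\infty(\Ob)$ of $\db g=f$. The given bounded solution is $g+h$ with $h\in H^\infty(\Omega)$. Apply part (2), and take $g+h_j$ for large $j$. \qed

\subsection{Main Theorem \ref{thm:mergelyan}}

By Main Theorem \ref{thm:density}, it suffices to approximate each $h\in A^\infty(\Omega)$ in $C^k(\Ob)$. The argument for this step is standard; compare \cite{Duf}.

Extend $h$ smoothly to $\C^2$. Then $\db h$ vanishes to infinite order on $\Ob$, so for every $\ell$ its $C^k$ norm on $D_j$ is $O(\epsilon_j^\ell)$. By H\"ormander's theorem \cite{Ho}, there are $u_j$ on $D_j$ with $\db u_j=\db h$ and
\[
\norm{u_j}_{L^2(D_j)}\le C\norm{\db h}_{L^2(D_j)},
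\]
where $C$ is independent of $j$. Every ball of radius $r_j=\epsilon_j^\lambda$ centered in $\Ob$ lies in $D_j$. The interior estimates for $\db$ on these balls give
\[
\norm{u_j}_{C^k(\Ob)}\le Cr_j^{-k-2}\big(\norm{u_j}_{L^2(D_j)}+\norm{\db h}_{C^k(D_j)}\big)\longrightarrow0 .
\]
The functions $h-u_j$ belong to $\cO(\Ob)$ and converge to $h$ in $C^k(\Ob)$.

If $\Omega$ has a defining function that is plurisubharmonic near $M$, its small positive level sets bound pseudoconvex neighborhoods of $\Ob$. These satisfy the hypothesis with $\lambda=2$. \qed

\section{Some Comments about Dimensions Higher than $2$}\label{section:higher}

We used the dimension in an essential way when solving \eqref{eq:system}. In $\C^2$ there is a single tangential Cauchy-Riemann operator, so the system has no compatibility conditions. In $\C^n$ with $n\ge3$, the corresponding system is overdetermined, and its compatibility conditions depend on the rank of the Levi form. We do not know how to solve it in general, and our results leave Sibony's question open for $n\ge3$.

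We also do not know whether the quantitative hypothesis of Main Theorem \ref{thm:mergelyan} can be replaced by the mere existence of a Stein neighborhood basis. By Main Theorem \ref{thm:density}, Mergelyan's theorem for such domains in $\C^2$ is now equivalent to a positive answer to Sibony's second question \cite[Problem 5.1.2]{List}, which concerns only functions in $A^\infty(\Omega)$.

\end{document}
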